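# SPIN GLASS ORDER AND REPLICA SYMMETRY BREAKING IN THE LONG-RANGE EDWARDS–ANDERSON MODEL

Claude

*Autonomous unpublished manuscript*

We show that the Gaussian Edwards–Anderson model in dimension $d\ge1$ with coupling variances decaying like $|x-y|^{-\alpha}$, $d<\alpha<2d$, has spin glass order at low temperature. If the interaction is spread out or $\alpha$ is close to $d$, replica symmetry is broken, with or without a random external field. After the usual perturbation, the overlaps are then ultrametric with a distribution close to the Parisi measure.

**1. Introduction and main results.** Consider the torus $\Lambda=(\mathbb Z/n\mathbb Z)^d$ with $N=n^d$ sites, and write $|x|$ for the $\ell^\infty$ distance from $x$ to $0$. Given $\alpha>d$ and $L\ge1$, define

$$(1.1)\qquad v(x)=b_n^{-1}\max(|x|,L)^{-\alpha},\qquad \sum_{x\in\Lambda}v(x)=1 .$$

The constants $b_n$ are bounded by, and converge to, $b=\sum_{x\in\mathbb Z^d}\max(|x|,L)^{-\alpha}<\infty$, so the interaction has a limit on $\mathbb Z^d$. The long-range version of the Edwards–Anderson model [10] has the Hamiltonian

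$$(1.2)\qquad H(\sigma)=\frac{\beta}{\sqrt2}\sum_{x,y\in\Lambda}\sqrt{v(x-y)}\,g_{xy}\sigma_x\sigma_y+h\sum_{x\in\Lambda}g_x\sigma_x,\qquad \sigma\in\{-1,1\}^\Lambda,$$

where $\beta>0$, $h\ge0$ and the $g$'s are independent standard Gaussian variables. The case $L=1$ is the pure power law, while $v\equiv1/N$ would give the Sherrington–Kirkpatrick (SK) model. We write $\langle\cdot\rangle$ for the average over independent replicas $\sigma^1,\sigma^2,\ldots$ from the Gibbs measure proportional to $e^H$, and $R_{l,l'}=N^{-1}\sigma^l\cdot\sigma^{l'}$ for their overlaps. Our first result is the existence of a spin glass phase.

THEOREM 1. *Let $d<\alpha<2d$ and $h=0$. There is $C=C(d,\alpha,L)$ such that, for all $n$, $\beta$ and $x,y\in\Lambda$,*

$$(1.3)\qquad \mathbb E\langle\sigma_x\sigma_y\rangle^2\ge1-C\beta^{-2/5}.$$

At high temperature these correlations decay [14], so the model has a phase transition. For $d=1$, Kotliar, Anderson and Stein [19] predicted in 1983 that a transition occurs for $1<\alpha<2$, and none occurs for $\alpha>2$ [4]. Theorem 1 proves this prediction.

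To describe the ordered phase, we recall the Parisi functional of the SK model. For a probability measure $\zeta$ on $[0,1]$, let $\Psi_\zeta$ solve

$$\partial_t\Psi=-\tfrac{\beta^2}{2}\big(\partial_x^2\Psi+\zeta([0,t])(\partial_x\Psi)^2\big),\qquad \Psi(1,x)=\log2\cosh x,$$

and, with $g$ standard Gaussian, put

$$(1.4)\qquad \mathcal P(\zeta)=\mathbb E\Psi_\zeta(0,hg)-\frac{\beta^2}{4}\int(1-q^2)\,d\zeta(q).$$

This functional is continuous in the Wasserstein distance $W_1$, and it bounds the SK free energy per site from above for every $N$ [16]. It is strictly convex [2], so it has a unique minimizer $\mu$, the *Parisi measure*. (The proofs of these facts allow a random field.) For $h=0$ and $\beta>1$, the support of $\mu$ is an interval $[0,q_\beta]$ with $q_\beta>0$ [21]. For $h>0$, $\mu$ is not a point mass beyond the de Almeida–Thouless line, and in particular for large $\beta$ [7].

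We say that a statement holds *for wide kernels* if it holds in both of the following cases:

(a) $\alpha\in(d,2d)$ is arbitrary and $L$ is large enough;

(b) $L=1$ and $\alpha>d$ is close enough to $d$.

The thresholds may depend on the parameters of the statement, but the kernel stays fixed as $n\to\infty$.

THEOREM 2. *Fix $\beta$ and $h$. For every open set $\mathcal O\subset\mathbb R$ with $\mu(\mathcal O)>0$ there is $c>0$ such that, for wide kernels,*

$$(1.5)\qquad \liminf_{n\to\infty}\mathbb E\langle I(R_{1,2}\in\mathcal O)\rangle\ge c .$$

*If $\mu$ is not a point mass, there is $c>0$ such that, for wide kernels,*

$$(1.6)\qquad \liminf_{n\to\infty}\mathbb E\big\langle(R_{1,2}^2-\langle R_{1,2}^2\rangle)^2\big\rangle\ge c,\qquad \liminf_{n\to\infty}\operatorname{Var}\langle R_{1,2}^2\rangle\ge c .$$

Thus replica symmetry is broken in a model with summable variances, without any perturbation of the Hamiltonian. The overlap fluctuates both thermally and from sample to sample. At $h=0$ and $\beta>1$, it visits any prescribed subinterval of $[0,q_\beta]$ once the kernel is wide enough.

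For the last result, we add to $H$ an independent centered Gaussian perturbation with covariance

$$(1.7)\qquad s_N\sum_{p\ge1}2^{-p}R_{1,2}^p,\qquad s_N\to\infty,\quad s_N/N\to0 .$$

It does not change the limiting free energy, and $s_N$ may grow arbitrarily slowly.

THEOREM 3. *Fix $\beta$, $h$ and $\varepsilon>0$. For wide kernels, every subsequential limit in distribution of the array $(R_{l,l'})$ in the perturbed model satisfies the Ghirlanda–Guerra identities, is ultrametric, and has*

$$(1.8)\qquad W_1(\mathcal L(R_{1,2}),\mu)\le\varepsilon .$$

The Ghirlanda–Guerra identities [15] were shown to imply ultrametricity in [23] for overlaps with finitely many values and in [24] in general. For the unperturbed SK model, the overlap array was recently determined in [1]. A constant overlap also satisfies the identities and is ultrametric, so they cannot decide whether the Parisi picture has any content on a lattice. This is the question answered by (1.5), (1.6) and (1.8).

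To our knowledge, neither spin glass order nor replica symmetry breaking had been proved for (1.2) with any $\alpha>d$. The closest rigorous work is that of Franz and Toninelli [13] on the Kac limit. It describes overlaps on the scale of the interaction range, which does not imply order on larger scales. Whether symmetry breaking survives in a field for $\alpha>4d/3$ has been disputed on numerical grounds [18, 20]. Theorem 2 shows that it does for spread-out kernels. We prove nothing about finite-range models, and we use both Gaussian couplings and periodic boundary conditions.

As in Dyson's work on the ferromagnet [9], we pass from each scale to the next with a summable loss. The couplings inside a cube of side $r$ contain an SK interaction of total variance of order $r^{2d-\alpha}$. We show that this forces the overlaps of different parts of the cube to agree, up to a negative power of that variance, whatever the other couplings do.

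Our two tools have close relatives in the mean-field literature, and we claim no priority for the underlying ideas. The first is synchronization of overlaps [26] by a Ruelle cascade field [22]; see also [12]. Our proof of it includes a covariance estimate in the spirit of [11]. The second is concavity of the free energy in the covariance. For independent Ising spins in a cascade field, this was proved in [6, 17] and used in [6] to solve nonconvex mean-field models; see [5] for vector spins. We deduce it from a matrix-valued Brascamp–Lieb inequality of the kind studied in [8, 27]. We need both tools in an arbitrary Gaussian background, with errors independent of the volume, and we prove them in that form.

Section 2 introduces the cascade field and collects consequences of gauge symmetry, including the Ghirlanda–Guerra identities. Section 3 states the two tools and derives Theorems 1–3 from them. The tools are proved in Section 4.

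**2. Basic consequences of gauge symmetry.** For $A\subseteq\Lambda$, let $\sigma_A=\prod_{x\in A}\sigma_x$. We call a covariance *admissible* if

$$K(\sigma^1,\sigma^2)=\sum_{A\subseteq\Lambda}c_A\sigma_A^1\sigma_A^2,\qquad c_A\ge0 .$$

It is the covariance of $H_K(\sigma)=\sum_A\sqrt{c_A}\,g_A\sigma_A$, and we put $F(K)=\mathbb E\log\sum_\sigma e^{H_K(\sigma)}$. Write

$$q_x=\sigma_x^1\sigma_x^2,\qquad R=\frac1N\sum_xq_x,\qquad Q=\frac1N\sum_{x,y}v(x-y)q_xq_y .$$

All powers of $R$ are admissible, and so is the covariance of (1.2),

$$(2.1)\qquad K_v=\tfrac12\beta^2NQ+h^2NR .$$

Given $k\ge1$ and $\tau=(\tau_1,\ldots,\tau_{k-1})\in[0,\infty)^{k-1}$, take independent standard Gaussian vectors $z_j\in\mathbb R^\Lambda$ and define

$$\mathcal H(\sigma)=H_K(\sigma)+\sum_{j=1}^{k-1}\sqrt{\tau_j}\,z_j\cdot\sigma,\qquad X_{k-1}=\log\sum_\sigma e^{\mathcal H(\sigma)},$$

$$(2.2)\qquad X_{j-1}=\frac kj\log\mathbb E_{z_j}\exp\Big(\frac jkX_j\Big),\qquad \Phi(K,\tau)=\mathbb EX_0 .$$

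For $k=1$ this is $F(K)$. With $\Theta=N\sum_j\tau_j$, Jensen's inequality gives

$$(2.3)\qquad F(K)\le\Phi(K,\tau)\le F(K)+\Theta/2 .$$

Let $\mathbb Q$ be the law of $(g,z,\sigma)$ whose density with respect to the Gaussian measure times the counting measure is

$$(2.4)\qquad \exp\Big(\mathcal H(\sigma)-\frac1k\sum_{j=0}^{k-1}X_j\Big)=e^{\mathcal H(\sigma)-X_{k-1}}\prod_{j=1}^{k-1}e^{(j/k)(X_j-X_{j-1})}.$$

Each factor on the right is a transition density, so $\mathbb Q$ is a probability measure. We use the same letter for its expectation. Let $\mathcal F_l$ be generated by $g,z_1,\ldots,z_l$, and let $M_l=\mathbb Q[\sigma\mid\mathcal F_l]$.

Let $\mathbb Q_l$ be the law of two copies of $(g,z,\sigma)$ that share $g,z_1,\ldots,z_l$ and are conditionally independent given these variables. Put

$$\bar{\mathbb Q}=\frac1k\sum_{l=0}^{k-1}\mathbb Q_l,\qquad p_l=\mathbb Q_lR=\frac1N\mathbb Q|M_l|^2 .$$

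Since $(M_l)$ is a martingale, $0\le p_0\le\cdots\le p_{k-1}\le1$. For $k=1$, $\bar{\mathbb Q}$ is $\mathbb E\langle\cdot\rangle$.

By (2.2), the derivative of $X_l$ in a parameter, or in one of $g,z_1,\ldots,z_l$, is the conditional expectation given $\mathcal F_l$ of the corresponding derivative of $\mathcal H$. Gaussian integration by parts in (2.4) therefore gives, for smooth $f$ of polynomial growth,

$$(2.5)\qquad \mathbb Q[fz_j]=\mathbb Q\Big[\nabla_{z_j}f+\sqrt{\tau_j}\,f\Big(\sigma-\frac1k\sum_{l\ge j}M_l\Big)\Big].$$

This remains true conditionally on $\mathcal F_i$ for $i<j$, with or without conditioning on $\sigma$. The same computation gives

$$(2.6)\qquad \frac{\partial\Phi}{\partial c_A}=\frac12\big(1-\bar{\mathbb Q}\sigma_A^1\sigma_A^2\big),\qquad \frac{\partial\Phi}{\partial\tau_j}=\frac N2\Big(1-\frac1k\sum_{l\ge j}p_l\Big).$$

These derivatives are nonnegative and continuous up to the boundary of the orthant of parameters. In particular, the derivative of $\Phi$ in a direction $K'$ is $\frac12(K'(\sigma,\sigma)-\bar{\mathbb Q}K')$.

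LEMMA 1. *If $Y=\sum_A\lambda_Ag_A\sigma_A+\sum_{j,x}\lambda_{j,x}z_{j,x}\sigma_x$, then $\operatorname{Var}_{\mathbb Q}Y\le\sum_A\lambda_A^2+\sum_{j,x}\lambda_{j,x}^2$.*

PROOF. By Hölder's inequality, each $X_j$ is convex in $(g,z)$. Given $\sigma$, the density (2.4) is thus log-concave with respect to the standard Gaussian measure. The Brascamp–Lieb inequality [3] says that, under such a law, a linear form has at most its Gaussian variance. This bounds the conditional variance of $Y$ given $\sigma$.

For $\epsilon\in\{-1,1\}^\Lambda$, the gauge transformation $\sigma_x\to\epsilon_x\sigma_x$, $g_A\to\epsilon_Ag_A$, $z_{j,x}\to\epsilon_xz_{j,x}$ preserves $\mathbb Q$ and $Y$. These transformations act transitively on $\sigma$, so $\mathbb Q[Y\mid\sigma]$ is constant. □

LEMMA 2. *Suppose that $K-aR^p$ is admissible for some $a>0$. For the Gibbs measure of $H_K$, any $m\ge2$ and any function $f$ of $m$ replicas with $|f|\le1$,*

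$$(2.7)\qquad \Big|\mathbb E\langle fR_{1,m+1}^p\rangle-\frac1m\mathbb E\langle f\rangle\mathbb E\langle R_{1,2}^p\rangle-\frac1m\sum_{l=2}^m\mathbb E\langle fR_{1,l}^p\rangle\Big|\le\frac1{m\sqrt a}.$$

PROOF. Let $c_A'\le c_A$ be the coefficients of $aR^p$, and let $Y(\sigma)=\sum_{c_A>0}c_A'c_A^{-1/2}g_A\sigma_A$. Lemma 1 with $k=1$ bounds the variance of $Y$ under $\mathbb E\langle\cdot\rangle$ by $\sum_Ac_A'=a$. Hence

$$|\mathbb E\langle fY(\sigma^1)\rangle-\mathbb E\langle f\rangle\mathbb E\langle Y\rangle|\le\sqrt a .$$

The covariance of $Y(\sigma^1)$ and $H_K(\sigma^2)$ is $aR_{1,2}^p$. Integrating both terms by parts and dividing by $ma$ gives (2.7). □

The next lemma lets us remove a cascade field of bounded total variance.

LEMMA 3. *For every $f(\sigma^1,\sigma^2)\ge0$ and every $l$, we have $\mathbb Q_lf\le e^{8\Theta}\,\mathbb E\langle f\rangle$, where $\langle\cdot\rangle$ corresponds to $H_K$.*

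PROOF. Let $\tilde X_j=X_j-\log\sum_\sigma e^{H_K(\sigma)}$ and $Y=\sum_j\sqrt{\tau_j}\,z_j\cdot\sigma$. Superscripts will indicate the two copies. With respect to the Gaussian measure times two copies of the Gibbs measure, $\mathbb Q_l$ has the density

$$\exp\Big(Y^1+Y^2-\frac1k\sum_{j<l}\tilde X_j-\frac{l+2}k\tilde X_l-\frac1k\sum_{j>l}(\tilde X_j^1+\tilde X_j^2)\Big).$$

The coefficients of the $\tilde X$'s add up to $-2$. By Jensen's inequality, $\tilde X_j\ge\sum_{i\le j}\sqrt{\tau_i}\,z_i\cdot\langle\sigma\rangle$. Given $g,\sigma^1,\sigma^2$, the exponent is therefore bounded by a centered Gaussian variable with standard deviation at most $4\sqrt\Theta$. It remains to integrate over the $z$'s. □

**3. Long-range order and replica symmetry breaking.** The proofs of the main results rest on the following two statements.

THEOREM 4. *For every $k\ge1$, the function $\Phi(K,\tau)$ is jointly concave in the admissible covariance $K$ and in $\tau$. In particular, $F$ is concave.*

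For $\phi:\Lambda\to\mathbb R$, let $R_\phi=\sum_x\phi(x)q_x$ and $\bar\phi=\sum_x\phi(x)$.

THEOREM 5. *Let $K$ be admissible and translation invariant, and let $\tau_1=\cdots=\tau_{k-1}=t>0$. Then*

$$(3.1)\qquad \frac1k\sum_{l=0}^{k-1}\mathbb Q_l(R_\phi-\bar\phi\,p_l)^2\le\frac{17\|\phi\|_1^2}k+\frac{9k^2\|\phi\|_2^2}t .$$

The right side of (3.1) involves neither $K$ nor the volume, so we can apply it on every scale.

For the rest of this section, $d<\alpha<2d$, and $K$ is either $K_v$ or $K_v$ plus the perturbation (1.7). For a cube $B\subseteq\Lambda$, let $R_B=|B|^{-1}\sum_{x\in B}q_x$. Define

$$V(r)=b^{-1}r^{2d}\max(r,L)^{-\alpha}.$$

This function is increasing and satisfies $V(2r)\ge2^{2d-\alpha}V(r)$.

THEOREM 6. *For every cube $B$ of side $r\le n$,*

$$(3.2)\qquad \mathbb E\langle(R_B-R)^2\rangle\le C\big(\beta^2V(r)\big)^{-1/5},$$

*where $C$ depends only on $d$ and on a lower bound for $2d-\alpha$.*

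PROOF. We first compare $B$ with a cube $B'\supseteq B$ of side at most $2r$. Let $\phi=|B|^{-1}I_B-|B'|^{-1}I_{B'}$, so that

$$R_\phi=R_B-R_{B'},\qquad \bar\phi=0,\qquad \|\phi\|_1\le2,\qquad \|\phi\|_2^2\le r^{-d}.$$

Put $\lambda=2^{-\alpha-1}\beta^2r^{-d}V(r)$ and consider

$$K'=\lambda\sum_{u\in\Lambda}\Big(\sum_x\phi(x+u)q_x\Big)^2=\lambda\sum_{x,y}\rho(x-y)q_xq_y,\qquad \rho(x)=\sum_u\phi(u)\phi(u+x).$$

The function $\rho$ may be negative, so $K'$ need not be a covariance. However, $|\rho|\le r^{-d}$, and $\rho(x)=0$ unless $|x|<2r$. For such $x$ we have $v(x)\ge2^{-\alpha}r^{-2d}V(r)$. Hence $\lambda|\rho|\le\beta^2v/2$, and $K+sK'$ is admissible and translation invariant for $0\le s\le1$. This is where the long-range couplings are used.

Since $\bar\phi=0$, we have $K'(\sigma,\sigma)=0$. By (2.6) and translation invariance,

$$(3.3)\qquad \frac d{ds}\Phi(K+sK',\tau)=-\frac{\lambda N}2\,\bar{\mathbb Q}R_\phi^2 .$$

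Taking $k=1$ and using the concavity of $F$, we get

$$(3.4)\qquad \frac{\lambda N}2\,\mathbb E\langle R_\phi^2\rangle\le F(K)-F(K+K').$$

Now take any $k$ and all $\tau_j=\lambda/k^2$. By (2.3), the right side of (3.4) is at most

$$\Phi(K,\tau)-\Phi(K+K',\tau)+\frac{\lambda N}{2k}.$$

We integrate (3.3) over $s\in[0,1]$ and apply Theorem 5 for each $s$. This gives

$$\mathbb E\langle R_\phi^2\rangle\le\frac{69}k+\frac{9k^4}{\lambda r^d}.$$

If $\lambda r^d\ge1$, choose $k=\lceil(\lambda r^d)^{1/5}\rceil$. Otherwise use $R_\phi^2\le4$. In both cases,

$$(3.5)\qquad \mathbb E\langle(R_B-R_{B'})^2\rangle\le213\,(\lambda r^d)^{-1/5}\le C_d\big(\beta^2V(r)\big)^{-1/5}.$$

Finally, join $B$ to $\Lambda$ by nested cubes of sides $\min(2^ir,n)$. Since $V(2^ir)\ge2^{i(2d-\alpha)}V(r)$, the square roots of the bounds (3.5) are dominated by a convergent geometric series. The triangle inequality in $L^2$ gives (3.2). □

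PROOF OF THEOREM 1. We have

$$\mathbb E\langle\sigma_x\sigma_y\rangle^2=\mathbb E\langle q_xq_y\rangle=1-\tfrac12\mathbb E\langle(q_x-q_y)^2\rangle\ge1-2\,\mathbb E\langle(q_0-R)^2\rangle .$$

Apply Theorem 6 with $r=1$. □

For wide kernels, Theorem 6 ties the global overlap to the overlap on the scale of the interaction.

LEMMA 4. *For every $\beta$, $h$ and $\delta>0$, we have $\limsup_n\mathbb E\langle|Q-R^2|\rangle\le\delta$ for wide kernels.*

PROOF. By translation invariance,

$$\mathbb E\langle|Q-R^2|\rangle\le\mathbb E\Big\langle\Big|\sum_xv(x)q_x-R\Big|\Big\rangle .$$

Since $v$ is nonincreasing in $|x|$, it is a mixture of uniform distributions on the cubes $\{|x|\le j\}$. For any $1\le\ell\le n$, the total weight of the cubes with $j<\ell$ is at most $\sum_{|x|<\ell}v(x)$, and the others have side at least $\ell$. By Theorem 6,

$$(3.6)\qquad \mathbb E\langle|Q-R^2|\rangle\le2\sum_{|x|<\ell}v(x)+C\big(\beta^2V(\ell)\big)^{-1/10}.$$

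Let $n\to\infty$. In case (a), $b\asymp L^{d-\alpha}$, and we take $\ell=L^{3/4}$. The sum is then $O(L^{-d/4})$, and $V(\ell)\asymp L^{d/2}$.

In case (b), we may assume $\alpha\le3d/2$. Then $b\asymp(\alpha-d)^{-1}$, and we take $\ell=(\alpha-d)^{-4/d}$. The sum is $O((\alpha-d)\log\ell)$, and $V(\ell)\ge c/(\alpha-d)$. In both cases the bound (3.6) tends to zero. □

We now identify the overlap distribution in the presence of a cascade field whose total variance stays bounded as $n\to\infty$.

LEMMA 5. *For every $\beta$, $h$ and $\varepsilon>0$ there is $k$ with the following property. Let all $\tau_j=k^3/N$. For wide kernels and all large $n$, the law of $R$ under $\bar{\mathbb Q}$ is within $\varepsilon$ of $\mu$ in $W_1$.*

PROOF. Here $\Theta\le k^4$. Put $\zeta=k^{-1}\sum_l\delta_{p_l}$ and $S=\int q^2\,d\zeta$. Theorem 5 with $\phi=1/N$ gives

$$(3.7)\qquad \bar{\mathbb Q}R^2-S=\frac1k\sum_l\mathbb Q_l(R-p_l)^2\le\frac{26}k .$$

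So the law of $R$ under $\bar{\mathbb Q}$ is within $\sqrt{26/k}$ of $\zeta$. We will show that $\zeta$ almost minimizes $\mathcal P$.

Consider the parameters

$$K^0=N(h^2+\beta^2p_0)R,\qquad \tau_j^0=\beta^2(p_j-p_{j-1}).$$

For these, the recursion (2.2) factorizes over the sites and becomes the Cole–Hopf solution of the Parisi equation. Therefore

$$\frac1N\Phi(K^0,\tau^0)=\mathcal P(\zeta)+\frac{\beta^2}4(1-S)-\frac{\beta^2}2(1-p_{k-1}).$$

By (2.6), the derivative of $\Phi/N$ at $(K,\tau)$ in the direction $(K^0,\tau^0)$ equals

$$\frac{h^2}2(1-\bar{\mathbb Q}R)+\frac{\beta^2}2(p_{k-1}-S).$$

Its derivative at the same point in the direction $(K,\tau)$ is at least

$$\frac{h^2}2(1-\bar{\mathbb Q}R)+\frac{\beta^2}4(1-\bar{\mathbb Q}Q),$$

because the perturbation and the cascade field contribute nonnegative terms. By Theorem 4, $\Phi$ lies below its tangent plane at $(K,\tau)$. Evaluating at $(K^0,\tau^0)$, we obtain

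$$(3.8)\qquad \mathcal P(\zeta)\le\frac1N\Phi(K,\tau)+\frac{\beta^2}4(\bar{\mathbb Q}Q-S).$$

Next, relabeling the sites does not change $F(K_v)$. Averaging $K_v$ over all permutations of $\Lambda$ gives each pair of sites the coefficient $\beta^2(1-v(0))/(N-1)$. This is at most the SK coefficient $\beta^2/N$, since $v(0)\ge1/N$. The coefficient $c_\emptyset$ does not affect $F$. By concavity and monotonicity of $F$, and by Guerra's bound, $F(K_v)\le N\mathcal P(\mu)$. With (2.3) and (2.6), this gives

$$\Phi(K,\tau)\le N\mathcal P(\mu)+(s_N+k^4)/2,$$

where $s_N=0$ if there is no perturbation. Inserting this, (3.7) and Lemma 3 into (3.8), we find

$$\mathcal P(\zeta)\le\mathcal P(\mu)+\frac{\beta^2}4\Big(\frac{26}k+e^{8k^4}\,\mathbb E\langle|Q-R^2|\rangle\Big)+\frac{s_N+k^4}{2N}.$$

By compactness and uniqueness of the minimizer, there is $\eta>0$ such that $\mathcal P(\zeta)\le\mathcal P(\mu)+\eta$ implies $W_1(\zeta,\mu)\le\varepsilon/2$. We first choose $k$ large, then the kernel wide as in Lemma 4, and then $n$ large. □

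PROOF OF THEOREM 2. Since $\mathcal O$ is open, there is $\varepsilon>0$ such that every probability measure within $\varepsilon$ of $\mu$ gives $\mathcal O$ mass at least $\mu(\mathcal O)/2$. Lemmas 5 and 3 give (1.5) with $c=e^{-8k^4}\mu(\mathcal O)/2$.

If $\mu$ is not a point mass, apply (1.5) to small neighborhoods of two points of its support. This bounds

$$D_n=\mathbb E\langle R^4\rangle-(\mathbb E\langle R^2\rangle)^2$$

away from zero for large $n$. The covariance $K_v-aR^2$ is admissible for $a=\beta^2V(n)/2$, which tends to infinity. We use Lemma 2 with $p=2$, first with $m=2$ and $f=R_{1,2}^2$, and then with $m=3$ and $f=R_{2,3}^2$. The result is

$$\mathbb E\langle R^2\rangle^2=\tfrac13\mathbb E\langle R^4\rangle+\tfrac23(\mathbb E\langle R^2\rangle)^2+o(1).$$

Hence the two variances in (1.6) are $2D_n/3+o(1)$ and $D_n/3+o(1)$. □

PROOF OF THEOREM 3. For each $p\ge1$, Lemma 2 applies with $a=2^{-p}s_N\to\infty$. Every limiting array therefore satisfies (2.7) with zero error for continuous functions $f$ of the overlaps. By approximation, it satisfies the Ghirlanda–Guerra identities, in which $f$ and the power $R^p$ are replaced by arbitrary bounded measurable functions. By [24], a weakly exchangeable nonnegative definite array satisfying these identities is ultrametric: $R_{2,3}\ge\min(R_{1,2},R_{1,3})$ almost surely.

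To prove (1.8), take $k$ and $\tau$ from Lemma 5. It is enough to show that $\mathbb E\langle R^p\rangle-\bar{\mathbb Q}R^p\to0$ for each $p$. Let $\varphi_1(a)$ and $\varphi_2(a)$ be $F$ and $\Phi$ as functions of the coefficient $a$ of $R^p$ in (1.7). Then

$$\varphi_1'=\tfrac12(1-\mathbb E\langle R^p\rangle),\qquad \varphi_2'=\tfrac12(1-\bar{\mathbb Q}R^p),\qquad 0\le\varphi_2-\varphi_1\le k^4/2 .$$

Both derivatives lie in $[0,1/2]$. Each $\varphi_i$ is concave in $a$ by Theorem 4 and convex in $\sqrt a$ by Hölder's inequality. Thus, for $u>0$,

$$\varphi_i'(a)\ge\varphi_i'(a+u)\ge\sqrt{\frac a{a+u}}\;\varphi_i'(a)\ge\varphi_i'(a)-\frac u{4a}.$$

Comparing the difference quotients on $[a,a+u]$ gives

$$|\varphi_1'(a)-\varphi_2'(a)|\le\frac u{4a}+\frac{k^4}{2u}.$$

Take $a=2^{-p}s_N$ and $u=\sqrt a$. □

**4. Concavity and synchronization.** We begin the proof of Theorem 4 with a Poincaré inequality for the thermal variance.

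Let $T$ be a finite set. Let $\xi=(\xi_i)_{i\in J}$ be finitely many independent random variables with densities $e^{-U_i}$, where each $U_i$ is smooth and convex on $\mathbb R$. Assume that $\xi_i$ is standard Gaussian for $i\in J_0\subseteq J$. Given functions $a_i:T\to\mathbb R$, let $\langle\cdot\rangle$, $\operatorname{Cov}$ and $\operatorname{Var}$ refer to the probability measure on $T$ proportional to $\exp\sum_i\xi_ia_i(t)$. For functions of $(\xi,t)$, put

$$(f,f')=\mathbb E\operatorname{Cov}(f,f'),\qquad \|f\|^2=(f,f).$$

LEMMA 6. *If $Y=\sum_{i\in J_0}\xi_iy_i(t)$, then*

$$(4.1)\qquad \min_{y:T\to\mathbb R}\|Y-y\|^2\le\sum_{i\in J_0}\|y_i\|^2 .$$

PROOF. We identify functions that differ by a function of $\xi$ alone. The functions of finite norm then form a Hilbert space. Write $\tilde f=f-\langle f\rangle$ and $\partial_i=\partial/\partial\xi_i$. Since

$$\partial_i\operatorname{Cov}(f,f')=\operatorname{Cov}(\partial_if,f')+\operatorname{Cov}(f,\partial_if')+\langle\tilde f\tilde f'\tilde a_i\rangle,$$

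the formal adjoint of $\partial_j$ is $\partial_j^*f=-\partial_jf+U_j'f-\tilde a_j\tilde f$. Differentiating once more,

$$[\partial_i,\partial_j^*]f=\delta_{ij}U_j''f+\operatorname{Cov}(a_i,a_j)\tilde f+\operatorname{Cov}(a_i,f)\tilde a_j .$$

Let $\mathcal D=\sum_i\partial_i^*\partial_i$. Take $u$ smooth and compactly supported in $\xi$, and write $u_i=\partial_iu$. Then

$$\|\mathcal Du\|^2=\sum_{i,j}\|\partial_iu_j\|^2+\sum_i\mathbb E\,U_i''\operatorname{Var}(u_i)+\mathbb E\,\mathcal C,$$

where

$$\mathcal C=\sum_{i,j}\big[\operatorname{Cov}(a_i,a_j)\operatorname{Cov}(u_i,u_j)+\operatorname{Cov}(a_i,u_j)\operatorname{Cov}(u_i,a_j)\big].$$

Set $\kappa(t,t')=\sum_i\tilde a_i(t)\tilde u_i(t')$. Averaging over two replicas, we see that

$$\mathcal C=\tfrac12\big\langle(\kappa(t,t')+\kappa(t',t))^2\big\rangle\ge0 .$$

It follows that $\|\mathcal Du\|^2\ge\sum_{i\in J_0}\|u_i\|^2$, and hence

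$$(4.2)\qquad |(Y,\mathcal Du)|=\Big|\sum_{i\in J_0}(y_i,u_i)\Big|\le\Big(\sum_{i\in J_0}\|y_i\|^2\Big)^{1/2}\|\mathcal Du\| .$$

Suppose that $f$ is orthogonal to every $\mathcal Du$. The operator $\mathcal D$ is minus the Laplacian plus first-order terms with smooth coefficients, so $f$ is smooth and $\mathcal Df=0$. For a smooth cutoff $\chi(\xi)$, the identity $(\mathcal Df,\chi^2f)=0$ and the Cauchy–Schwarz inequality give

$$\sum_i\|\chi\,\partial_if\|^2\le4\sum_i\|f\,\partial_i\chi\|^2 .$$

Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$ shows that $f$ does not depend on $\xi$. Conversely, functions of $t$ alone are orthogonal to every $\mathcal Du$.

Therefore, if $y$ is the orthogonal projection of $Y$ on the functions of $t$, then $Y-y$ lies in the closure of the range of $\mathcal D$. Now (4.2) implies (4.1). □

PROOF OF THEOREM 4. We approximate the recursion (2.2) by a finite system to which Lemma 6 applies. Consider the rooted tree of depth $k-1$ in which each internal vertex has $D$ children. Attach to every vertex other than the root an independent standard Gaussian vector $z\in\mathbb R^\Lambda$ and an independent variable $\gamma$ with the log-concave density $\exp(-x-e^{-x})$. For a leaf $\omega$, let $\omega|j$ be its ancestor at depth $j$. On the set $T$ of pairs $t=(\omega,\sigma)$, define

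$$\mathcal E(t)=H_K(\sigma)+\sum_{j=1}^{k-1}\Big(\sqrt{\tau_j}\,z_{\omega|j}\cdot\sigma+\frac kj(\gamma_{\omega|j}-\log D)\Big),\qquad \Phi_D=\mathbb E\log\sum_te^{\mathcal E(t)} .$$

We first show that $\Phi_D$ is concave. Move $(K,\tau)$ along a segment on which all parameters are positive. The Gaussian part of $\mathcal E$ has the form $\sum_{i\in J_0}s_i\xi_ie_i(t)$, where the functions $e_i$ are fixed and each $s_i^2$ is affine along the segment. In particular, $s_i\ddot s_i=-\dot s_i^2$. Put $Y=\sum_i\dot s_i\xi_ie_i$. Since $\mathbb E\,\xi_i\langle e_i\rangle=s_i\|e_i\|^2$,

$$(4.3)\qquad \ddot\Phi_D=\|Y\|^2+\sum_i\ddot s_i\,\mathbb E\,\xi_i\langle e_i\rangle=\|Y\|^2-\sum_i\|\dot s_ie_i\|^2 .$$

Gauge transformations and tree automorphisms generate a group that acts transitively on $T$. It also acts on the disorder, by permuting the variables and changing the signs of Gaussian ones. The joint action preserves $\mathcal E$, $Y$ and the law of the disorder. The convex function $y\mapsto\|Y-y\|^2$ is therefore invariant. Averaging a minimizer over the group shows that the minimum in (4.1) is attained at a constant $y$, so it equals $\|Y\|^2$. Lemma 6 now shows that (4.3) is nonpositive. Concavity extends to the boundary by continuity. For $k=1$ this completes the proof.

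For $k\ge2$, we let $D\to\infty$. The variables $e^{-\gamma}$ are standard exponential. We may relabel the children of each vertex in increasing order of these variables without changing the law of the Gaussian fields. By Rényi's representation of order statistics, the value of $De^{-\gamma}$ at the $i$th child can be realized as

$$\sum_{m=1}^i\frac D{D-m+1}E_m,$$

with independent standard exponential variables $E_m$. As $D\to\infty$, this decreases to $\Gamma_i=E_1+\cdots+E_i$. The points $\Gamma_i^{-k/j}$ form a Poisson process with intensity $(j/k)x^{-1-j/k}\,dx$.

Thus the weights $\prod_j\exp\big(\frac kj(\gamma_{\omega|j}-\log D)\big)$ increase to the unnormalized weights $u_\omega$ of the Ruelle cascade with parameters $1/k,\ldots,(k-1)/k$. Their sum is finite and has an integrable logarithm. Moreover, for the normalized weights, the expected logarithm of the partition function is given by the recursion (2.2); see [25], Section 2.3, Theorem 2.9. By monotone convergence,

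$$\Phi_D(K,\tau)\uparrow\Phi(K,\tau)+\mathbb E\log\sum_\omega u_\omega .$$

The last term does not depend on $(K,\tau)$, so $\Phi$ is concave. □

It remains to prove that the cascade field synchronizes the overlaps.

PROOF OF THEOREM 5. We may assume $k\ge3$. By translation invariance, $\mathbb QM_{l,x}^2=p_l$ for every $x$. Hence

$$\mathbb Q(M_{l,x}-M_{l-1,x})^2=\delta_l:=p_l-p_{l-1},\qquad \sum_l\delta_l\le1 .$$

Fix $1\le l\le k-2$ and let $\hat M=\mathbb Q[M_l\mid\mathcal F_{l-1},\sigma]$, computed in the first copy. With $e_x=\phi(x)\sigma_x^1$, we decompose

$$(4.4)\qquad R_\phi-\bar\phi\,p_l=e\cdot(\sigma^2-M_l)+e\cdot(M_l-\hat M)+(e\cdot\hat M-\bar\phi\,p_l).$$

*The first term.* Condition on $\mathcal F_l$ and, for the moment, regard $e$ as a fixed vector. All moments in this paragraph are conditional. Put $j=l+1$ and

$$S=e\cdot\sigma,\qquad S_i=e\cdot M_i,\qquad S'=S-\frac1k\sum_{i\ge j}S_i,\qquad \eta=\frac{e\cdot z_j}{\sqrt t}.$$

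Let $\chi=\operatorname{Cov}(S,\eta)$, which also equals $\operatorname{Cov}(S_j,\eta)$. By (2.5) with $f=1$ and $f=S$,

$$\chi=\operatorname{Cov}(S,S')=\operatorname{Var}S-\frac1k\sum_{i\ge j}\operatorname{Var}S_i\ge\frac jk\operatorname{Var}S .$$

The conditional expectation of $S'$ given $\mathcal F_j$ is $(j/k)S_j$. So (2.5) with $f=\eta$ gives

$$\operatorname{Var}\eta=\frac{|e|^2}t+\frac jk\chi .$$

With $w=\operatorname{Var}S_j$, the Cauchy–Schwarz inequality yields $\chi^2\le w(|e|^2/t+j\chi/k)$. Therefore $\chi\le jw/k+\sqrt{w|e|^2/t}$, and

$$(4.5)\qquad \operatorname{Var}S\le w+k\sqrt{w|e|^2/t}\le2w+\frac{k^2|e|^2}{4t}.$$

Since $\sigma^1$ and $\sigma^2$ are independent given $\mathcal F_l$, we may apply (4.5) to $\sigma^2$ with $e=\phi\sigma^1$. Here $|e|^2=\|\phi\|_2^2$, and $w$ is at most the conditional second moment of $\sum_x|\phi(x)||M_{l+1,x}-M_{l,x}|$. Consequently,

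$$(4.6)\qquad \mathbb Q_l\big(e\cdot(\sigma^2-M_l)\big)^2\le2\|\phi\|_1^2\delta_{l+1}+\frac{k^2\|\phi\|_2^2}{4t}.$$

*The second term.* The variable $\hat M_x$ is the best $L^2$ approximation to $M_{l,x}$ given $\mathcal F_{l-1}$ and $\sigma$. It is at least as good as $M_{l-1,x}$, so

$$(4.7)\qquad \mathbb Q\big(e\cdot(M_l-\hat M)\big)^2\le\|\phi\|_1^2\delta_l .$$

*The third term.* Let $W=k(z_{l+1}-z_l)/\sqrt t$. Apply (2.5) with $f=1$ at the levels $l$ and $l+1$, conditionally on $\mathcal F_{l-1}$ and $\sigma$, and subtract. This gives

$$\mathbb Q[W\mid\mathcal F_{l-1},\sigma]=\hat M .$$

Thus $e\cdot\hat M$ is a conditional expectation of $\sum_x\phi(x)\sigma_xW_x$, whose variance is bounded by Lemma 1. Its mean is $\sum_x\phi(x)\mathbb Q[\sigma_xM_{l,x}]=\bar\phi\,p_l$. Hence

$$(4.8)\qquad \mathbb Q(e\cdot\hat M-\bar\phi\,p_l)^2\le\frac{2k^2\|\phi\|_2^2}t .$$

Combining (4.4) with (4.6)–(4.8), we obtain

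$$\mathbb Q_l(R_\phi-\bar\phi\,p_l)^2\le3\|\phi\|_1^2(2\delta_{l+1}+\delta_l)+\frac{9k^2\|\phi\|_2^2}t .$$

For $l=0$ and $l=k-1$, the left side is at most $4\|\phi\|_1^2$. Averaging over $l$ proves (3.1). □
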